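\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\brk}[1]{\langle#1\rangle}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bfu}{\mathbf u}
\newcommand{\bfB}{\mathbf B}
\newcommand{\bfU}{\mathbf U}
\newcommand{\bfH}{\mathbf H}
\newcommand{\bfV}{\mathbf V}
\newcommand{\barB}{\bar{\mathbf B}}
\newcommand{\calB}{\mathcal B}
\newcommand{\calE}{\mathcal E}
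\newcommand{\calL}{\mathcal L}
\newcommand{\calN}{\mathcal N}
\newcommand{\calO}{\mathcal O}
\newcommand{\calS}{\mathcal S}
\newcommand{\calU}{\mathcal U}
\newcommand{\df}{\mathrm{df}}
\newcommand{\pfstep}[1]{\medskip\noindent\textit{#1.}}

\begin{document}

\title[Generic nonexistence for Hall and electron MHD]{On the Cauchy problem for the Hall and electron magnetohydrodynamic equations: generic nonexistence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the incompressible Hall- and electron-MHD equations without resistivity are ill-posed near every initial datum, in every Sobolev space above the energy class. For each $s>0$ and each domain $\bbT^k\times\bbR^{3-k}$, $0\le k\le3$, a Baire generic datum in $H^s$ has no solution that obeys the energy inequality and whose magnetic field stays bounded in $H^s$ for a positive time. No symmetry, degeneracy or uniqueness is assumed, and fractional resistivity of any order less than $1$ is allowed.

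For resistivity of the critical order $1$, we prove generic nonexistence in an explicit open set of data in $H^s$, $s>\frac52$. This answers the question of large data local wellposedness in these spaces in the negative. Finally, without resistivity, generic smooth data on a noncompact domain have no admissible solution even in $H^{5/2}$ or $W^{2,\infty}$.
\end{abstract}

\maketitle

\section{Introduction}

The incompressible Hall-magnetohydrodynamic system, which goes back to Lighthill \cite{Light}, describes the velocity $\bfu$ and the magnetic field $\bfB$ of a plasma whose electrons move relative to its ions. With viscosity $\nu\ge0$ and fractional resistivity $\eta\ge0$, it reads
\begin{equation}\tag{Hall-MHD}\label{eq:hall}
\left\{\begin{aligned}
&\rd_t\bfu+\bfu\cdot\nb\bfu+\nb\mathbf p-\nu\Delta\bfu=\bfB\cdot\nb\bfB,\\
&\rd_t\bfB-\curl(\bfu\times\bfB)+\curl((\curl\bfB)\times\bfB)+\eta(-\Delta)^\alpha\bfB=0,\\
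&\nb\cdot\bfu=\nb\cdot\bfB=0.
\end{aligned}\right.
\end{equation}
Setting $\bfu=0$ and dropping the first equation gives the electron-MHD system
\begin{equation}\tag{E-MHD}\label{eq:emhd}
\rd_t\bfB+\curl((\curl\bfB)\times\bfB)+\eta(-\Delta)^\alpha\bfB=0,\qquad\nb\cdot\bfB=0.
\end{equation}

Jeong and Oh \cite{JO1} discovered that for $\eta=0$ these systems are ill-posed near certain symmetric magnetic fields that vanish on a surface. They also constructed small data in $H^s$, $s>\frac72$, that have no solution in $H^s$; the case of $\bbR^3$ is in \cite{JO3}. In the opposite direction, they proved wellposedness of \eqref{eq:emhd} on $\bbR^3$ for nonvanishing, nontrapping fields that approach a nonzero constant in a summable way \cite{JO2}.

These results leave open how much of a Sobolev space the illposedness occupies. We show that it occupies a residual set, for every $s>0$, on every flat domain and around any of the uniform background fields specified below.

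\subsection{Admissible solutions and spaces of data}
Let $M=\bbT^k\times\bbR^{3-k}$ with $0\le k\le3$. Fix a constant vector $\barB$ tangent to the factor $\bbR^{3-k}$. Thus $\barB$ may be $0$, and it must be $0$ on $\bbT^3$. We write $H^s_\df$ for the divergence-free fields in $H^s(M)$, and $H^\infty=\bigcap_sH^s$.

We call $(\bfu,\bfB)$ an \emph{admissible solution} on $[0,T]$ if $w=(\bfu,\bfB-\barB)$ is weakly continuous in time with values in $L^2_\df$, satisfies the equations when tested against $C^1([0,T];H^\infty_\df)$, and obeys
\begin{equation}\label{eq:energy}
\tfrac12\nrm{w(t)}_{L^2}^2+\int_0^t\nu\nrm{\nb\bfu}_{L^2}^2+\eta\nrm{(-\Delta)^{\alpha/2}(\bfB-\barB)}_{L^2}^2\,\ud t'\le\tfrac12\nrm{w(0)}_{L^2}^2
\end{equation}
for all $t\in[0,T]$. The Hall term is understood as $\curl\nb\cdot(\bfB\otimes\bfB)$. For $\alpha\le1$, inequality \eqref{eq:energy} is automatic when $w\in L^\infty_t(H^1\times H^{3/2})$, since then $\rd_tw\in L^\infty_tH^{-1}$ and the equations can be tested against $w$. In particular, it holds in the solution classes of the nonexistence theorems in \cite{JO1,JO3}.

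Magnetic data are taken in $\calB^s=\barB+H^s_\df$. Velocity data are taken in a space $\calU$, which may be $H^r_\df$ for any $0\le r\le\infty$, or a single element of $H^\infty_\df$ such as $0$. Every result below holds for both systems; for \eqref{eq:emhd}, all velocities are set to zero. Recall that a set is \emph{meager} if it is a countable union of nowhere dense sets. By Baire's theorem, a meager subset of any of our spaces has dense complement.

\subsection{Nonexistence in Sobolev spaces}

\begin{maintheorem}[Generic nonexistence]\label{thm:main}
Let $s>0$, $\nu,\eta\ge0$ and $0\le\alpha<\frac12$. The set of $(\bfu_0,\bfB_0)\in\calU\times\calB^s$ that have, for some $T>0$, an admissible solution with
\begin{equation}\label{eq:class}
\bfB-\barB\in L^\infty([0,T];H^s)
\end{equation}
is meager. On $\bbT^3$, this remains true if the mean of $\bfB_0$ is prescribed to be any vector in $\bbQ^3$, for example zero. If $s<\frac32$, the same conclusions hold for all $0\le\alpha\le1$.
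\end{maintheorem}

The range $s>0$ cannot be enlarged, since every admissible solution satisfies \eqref{eq:class} with $s=0$. For $\alpha>\frac12$ and $\eta>0$, local wellposedness holds in $H^s(\bbR^3)$ for $s>\frac52$ \cite{CWW}. For $\alpha=1$ and $\nu,\eta>0$, it holds for $s>\frac32$ \cite{Dai1}, so the threshold in the last sentence of the theorem is sharp up to the endpoint. Taking $M=\bbR^3$ and $\barB=e_3$, we also see that the $\ell^1$ summability assumed in \cite{JO2} cannot be replaced by $\bfB_0-e_3\in H^s$, however large $s$ is and however small the norm.

\subsection{Nonexistence in the critically dissipative case}
For $\alpha=\frac12$, small data in $H^s(\bbR^3)$, $s>\frac52$, give global solutions \cite{ZZ}; see also \cite{JO1}. Local wellposedness for large data is recorded as open in \cite{YZ,Zhu}. We show that it fails. A zero $x_0$ of $\bfB_0$ is called \emph{nondegenerate} if $\nb\bfB_0(x_0)$ is invertible.

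\begin{maintheorem}[Critical dissipation]\label{thm:critical}
Let $\alpha=\frac12$, $\eta>0$, $\nu\ge0$ and $s>\frac52$. Let $\calB^s_\eta\subset\calB^s$ be the nonempty open set of fields that have a nondegenerate zero at which $\nb\bfB_0$ has an eigenvalue $z$ with
\[
s\,|\Re z|>\eta.
\]
The data in $\calU\times\calB^s_\eta$ that have an admissible solution satisfying \eqref{eq:class} for some $T>0$ form a meager set.
\end{maintheorem}

\subsection{Nonexistence for smooth data}
For an open set $\Omega\subseteq M$, let $\calB^\infty(\Omega)$ be the closure in $H^\infty$ of the smooth divergence-free fields with compact support in $\Omega$. If $M$ is noncompact, then $\calB^\infty(M)=H^\infty_\df$.

\begin{maintheorem}[Smooth data]\label{thm:smooth}
Let $\eta=0$, $\nu\ge0$ and $\barB=0$. Let $\Omega\subseteq M$ be any nonempty open set other than $\bbT^3$ itself. The set of $(\bfu_0,\bfB_0)\in\calU\times\calB^\infty(\Omega)$ that have, for some $T>0$, an admissible solution with
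\[
\bfB\in L^\infty([0,T];H^{5/2})\quad\text{or}\quad\bfB\in L^\infty([0,T];W^{2,\infty})
\]
is meager.
\end{maintheorem}

Taking $\Omega$ to be a ball, we obtain on every $M$ arbitrarily small $C^\infty_c$ data with $\bfu_0=0$ that have no such solution.

\subsection{Main ideas}
By a relative energy inequality, a smooth approximate solution controls every admissible solution with $L^2$-nearby data. One approximate solution with norm inflation therefore excludes an \emph{open} set of data. It remains to produce such approximate solutions near a dense set of data, and we do so in three ways.

\subsubsection*{Stretching along field lines}
High frequency waves follow the Hamiltonian $\pm(\bfB\cdot\xi)|\xi|$. On its zero set, this flow is a time change of the cotangent lift of the flow of $\bfB$. Any stretching transversal to the field lines therefore raises the frequency of a wave packet. This gives Theorem~\ref{thm:critical}, and Theorem~\ref{thm:main} for $s>1$. On $\bbT^3$, the difficulty is to create stretching by a $C^\infty$-small perturbation of an arbitrary nonvanishing field. We show that a field with rational mean and bounded stretching has a closed field line with trivial linearized return map, and we perturb there.

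\subsubsection*{A resonant cascade}
For $s\le1$, such wave packets are no longer small perturbations, and we use a nonlinear mechanism instead. In a strong uniform field, only resonant triads of waves interact. We design a chain of triads with no other resonances, along which the dynamics is a discrete transport equation in frequency. For $s<\frac32$, this solution can be inserted at a small scale into any background.

\subsubsection*{Degeneration at a moving null surface}
For Theorem~\ref{thm:smooth} we use the degenerating wave packets of \cite{JO1}, placed very close to a small piece of a null surface. The surface is carried by the electron fluid. In Lagrangian coordinates, the background enters only through a perturbation of the metric, so it needs no symmetry.

\subsection{Discussions}
\subsubsection*{Earlier illposedness results}
Besides the results quoted above, \cite{JO1} proves sharp growth rates for the linearized equations around its symmetric backgrounds. It also proves unboundedness of a hypothetical solution map, with arbitrary loss of derivatives for $\eta=0$ and with limited loss for $\alpha<\frac12$. For \eqref{eq:hall} on $\bbR^3$, \cite{JO3} obtains unboundedness with limited loss. Nonexistence of smooth solutions to \eqref{eq:emhd} for some Gevrey data on $\bbT^3$ is stated in a remark in \cite{JO1}.

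At supercritical regularity, norm inflation within symmetry classes is due to Dai \cite{Dai2}, Yang--Zhu \cite{YZ} and Zhu \cite{Zhu}. The last paper covers $1<s<\frac72$ on $\bbR^3$ in the absence of dissipation. All these works concern specially constructed data.

\subsubsection*{Sources of the methods}
The relative energy method is classical; see \cite{Wie}. For the use of Baire's theorem to pass from norm inflation to generic loss of regularity, see \cite{GG}. Necessary conditions for wellposedness along bicharacteristics go back to Mizohata \cite{Miz} and Ichinose \cite{Ich}, and geometric optics along stretching trajectories is a standard tool in fluid stability \cite{FV,LH}. The Hamiltonian above was used in \cite{JO1,JO2}. The cascade uses the helical decomposition \cite{Wal,GB} and resonant averaging as in \cite{BMN}. The idea of designing a finite resonant set that transfers energy comes from \cite{CKSTT}.

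\subsubsection*{What is not proved}
We do not know whether Theorem~\ref{thm:smooth} holds for $\Omega=\bbT^3$, or for $\eta>0$ and $0<\alpha<\frac12$. Nor do we determine the exact boundary of wellposedness when $\alpha=\frac12$.

\subsection{Notation and organization of the paper}
We write $\bbT=\bbR/2\pi\bbZ$. The symbols $\nrm\cdot$ and $\brk{\cdot,\cdot}$ denote the $L^2$ norm and inner product, $\bbP$ is the Leray projection, and $P_{>R}$ is the projection to frequencies $|\xi|>R$. We set $Q(b)=\curl((\curl b)\times b)$. For divergence-free fields we use $\curl(a\times b)=b\cdot\nb a-a\cdot\nb b$. A datum is \emph{smooth} if $\bfu_0,\bfB_0-\barB\in H^\infty_\df$.

Section~\ref{sec:criterion} contains the nonexistence criterion, and Section~\ref{sec:stretch} the density of stretching fields. Section~\ref{sec:wkb} proves Theorem~\ref{thm:critical} and the case $s>1$ of Theorem~\ref{thm:main}. Section~\ref{sec:cascade} proves the case $s<\frac32$, and Section~\ref{sec:smooth} proves Theorem~\ref{thm:smooth}.

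\section{The relative energy inequality and a nonexistence criterion}\label{sec:criterion}

For $(\bfU,\bfH-\barB)\in C^1([0,T];H^\infty_\df)$, define the residuals
\begin{align*}
f&=\rd_t\bfU+\bbP(\bfU\cdot\nb\bfU-\bfH\cdot\nb\bfH)-\nu\Delta\bfU,\\
g&=\rd_t\bfH-\curl(\bfU\times\bfH)+Q(\bfH)+\eta(-\Delta)^\alpha\bfH.
\end{align*}
For \eqref{eq:emhd}, take $\bfU=0$ and omit $f$.

\begin{lemma}\label{lem:relative}
There is an absolute constant $C_0$ such that every admissible solution on $[0,T]$ satisfies
\[
\nrm{(\bfu-\bfU,\bfB-\bfH)(T)}\le e^{C_0\int_0^T(\nrm{\nb\bfU}_{L^\infty}+\nrm{\nb\bfH}_{W^{1,\infty}})\ud t}\Big(\nrm{(\bfu-\bfU,\bfB-\bfH)(0)}+\int_0^T\nrm{(f,g)}\,\ud t\Big).
\]
\end{lemma}

\begin{proof}
Write the system as $\rd_tw+\calN(w)+\mathcal Dw=0$, where $\mathcal D\ge0$ is the dissipation. Put $W=(\bfU,\bfH-\barB)$ and $(v,b)=w-W$. For smooth $w$ we have $\brk{\calN(w),w}=0$. Hence, integrating by parts,
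\begin{align*}
&\brk{\calN(w),W}+\brk{\calN(W),w}=-\brk{\calN(w)-\calN(W),w-W}\\
&\qquad=\int b\cdot(b\cdot\nb\bfU)-v\cdot(v\cdot\nb\bfU)+v\cdot(b\cdot\nb\bfH)-b\cdot(v\cdot\nb\bfH)-b\cdot(b\cdot\nb\curl\bfH).
\end{align*}
Once all derivatives are moved onto $W$, the first and last expressions are continuous in $w\in L^2_\df$. They therefore agree for all such $w$.

Now expand $\nrm{w-W}^2$. Use \eqref{eq:energy} for $\nrm w^2$, and test the equation against $W$ to compute $\brk{w,W}$. Discarding $\brk{\mathcal D(w-W),w-W}\ge0$, we get
\[
\tfrac12\nrm{(w-W)(t)}^2\le\tfrac12\nrm{(w-W)(0)}^2+\int_0^t\brk{\calN(w),W}+\brk{\calN(W),w}-\brk{(f,g),w-W}\,\ud t'.
\]
Gronwall's inequality completes the proof.
\end{proof}

Fix a smooth datum $(\bfu_0,\bfB_0)$ and an integer $m\ge0$. The equations recursively determine all time derivatives at $t=0$ of a formal solution. These lie in $H^\infty_\df$, because $H^\infty$ is an algebra preserved by $\bbP$ and $(-\Delta)^\alpha$. Let $(\bfU_a,\bfB_a)$ be the resulting Taylor polynomial of degree $m$ in $t$. Its residuals are $O(t^m)$ in every Sobolev norm for $0\le t\le1$. Set
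\[
\bfV_a=\bfU_a-\curl\bfB_a,\qquad
\calL b=\rd_tb-\curl(\bfV_a\times b)+\curl((\curl b)\times\bfB_a)+\eta(-\Delta)^\alpha b.
\]

By a \emph{perturbation} on $[0,T]$, $T\le1$, we mean a smooth, real, compactly supported, divergence-free field $b(t,x)$. In all our constructions $b(0)$ is a curl, so adding it does not change the mean on $\bbT^3$. Define
\[
\calE(b)=C_a\,e^{C_0\int_0^T\nrm{\nb b}_{W^{1,\infty}}\ud t}\Big(T^{m+1}+\int_0^T\nrm{\calL b+Q(b)}+\nrm{\bfB_a\cdot\nb b}+\nrm b+\nrm{b\cdot\nb b}\,\ud t\Big).
\]
Apply Lemma~\ref{lem:relative} with $(\bfU,\bfH)=(\bfU_a,\bfB_a+b)$. If $C_a$ is large enough, depending only on $(\bfU_a,\bfB_a)$ and the equation, then
\begin{equation}\label{eq:stability}
\nrm{(\bfB-\bfB_a-b)(T)}\le\calE(b)
\end{equation}
for every admissible solution on $[0,T]$ whose datum is within $T^{m+1}$ of $(\bfu_0,\bfB_0+b(0))$ in $L^2$.

For a space $X$ and an integer $N\ge1$, let $\calS_N(X)$ be the set of data that have an admissible solution on $[0,1/N]$ with $\sup_t\nrm{\bfB(t)-\barB}_X\le N$. By weak continuity, the essential supremum equals the supremum for our choices of $X$. To prove the theorems, it is therefore enough to show that each $\calS_N(X)$ is nowhere dense in the relevant space of data.

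\begin{lemma}[Nonexistence criterion]\label{lem:criterion}
Let $R$ be large enough, depending on $\bfB_a$ and $s$. Suppose that $b$ is a perturbation on $[0,T]$, where $T\le1/N$, and that
\begin{equation}\label{eq:criterion}
\nrm{P_{>R}b(T)}>\calE(b)+(N+1)R^{-s}.
\end{equation}
Then an $L^2$-neighborhood of $(\bfu_0,\bfB_0+b(0))$ is disjoint from $\calS_N(H^s)$.
\end{lemma}

\begin{proof}
Since $\bfB_a$ is smooth, $\nrm{P_{>R}(\bfB_a(T)-\barB)}\le R^{-s}$ for large $R$. A solution as in the definition of $\calS_N(H^s)$ satisfies $\nrm{P_{>R}(\bfB(T)-\barB)}\le NR^{-s}$. Thus \eqref{eq:stability} would contradict \eqref{eq:criterion}.
\end{proof}

\section{Stretching along magnetic field lines}\label{sec:stretch}

Let $\phi_\sigma$ be the flow of a smooth field $\bfB$. A covector $\xi$ at $x$ is transported to $\xi(\sigma)=(D\phi_\sigma(x))^{-\top}\xi$, and this preserves the condition $\xi\perp\bfB$. For $\kappa\ge0$, define
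\[
\Gamma_\kappa(\bfB)=\sup\big\{e^{-\kappa|\sigma|}|\xi(\sigma)|:\ \sigma\in\bbR,\ \bfB(x)\ne0,\ \xi\perp\bfB(x),\ |\xi|=1\big\}.
\]

\begin{lemma}\label{lem:zero}
Suppose that $\bfB$ has a nondegenerate zero $x_0$, and that $A=\nb\bfB(x_0)$ has an eigenvalue with $|\Re z|>\kappa$. Then $\Gamma_\kappa(\bfB)=\infty$. In particular, $\Gamma_0(\bfB)=\infty$ whenever $\bfB$ has a nondegenerate zero.
\end{lemma}

\begin{proof}
Fix $\sigma$ and a unit vector $\xi$. Since $\bfB$ is a local diffeomorphism at $x_0$, there are $x_n\to x_0$ with $0\ne\bfB(x_n)\perp\xi$. Letting $n\to\infty$ gives $\Gamma_\kappa\ge e^{-\kappa|\sigma|}|e^{-\sigma A^\top}\xi|$, which is unbounded in $(\sigma,\xi)$. For the last claim, note that an invertible real $3\times3$ matrix has a nonzero real eigenvalue.
\end{proof}

\begin{proposition}\label{prop:dense}
For every $G$ and $s$, the smooth fields with $\Gamma_0>G$ are dense in $\calB^s$. On $\bbT^3$, they are also dense among the fields with any prescribed mean in $\bbQ^3$.
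\end{proposition}

\begin{proof}
A zero of a smooth field can be made nondegenerate by adding a small compactly supported curl that is linear and invertible near the zero. By Lemma~\ref{lem:zero}, fields with a zero need no further discussion.

\pfstep{(i) noncompact domains}
Compactly supported fields are dense in $H^s_\df$, $s\le\infty$. Indeed, after removing small and large frequencies, a field is the curl of an $H^\infty$ potential, and the potential can be cut off. So we may assume that $\bfB-\barB$ has compact support. If $\barB=0$, then $\bfB$ has zeros. Otherwise, choose coordinates in which $\barB=|\barB|e_3$, and add
\[
\beta=L^{-3/4}\curl\big(\chi(x_3/L)\,\zeta(x_1,x_2)\,x_1x_2\,e_3\big).
\]
Here $\chi\in C^\infty_c(1,4)$ equals $1$ on $[2,3]$, and $\zeta$ is supported in the unit disc and equals $1$ near $0$. Then $\nrm\beta_{H^s}\lesssim L^{-1/4}$. For large $L$, the segment $\{(0,0)\}\times[2L,3L]$ is a field line of $\bfB+\beta$. Along it the gradient is $L^{-3/4}\operatorname{diag}(1,-1,0)$, so the covector $e_2$ grows by the factor $\exp(L^{1/4}/|\barB|)$.

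\medskip
Now let $M=\bbT^3$. It suffices to treat a smooth nonvanishing $\bfB$ with mean $\mathbf m\in\bbQ^3$ and $\Gamma:=\Gamma_0(\bfB)<\infty$. We lift $\bfB$ to $\bbR^3$ when convenient.

\pfstep{(ii) field lines are parallel}
Write $D\phi_\sigma(x)v=c(\sigma)\bfB+n(\sigma)$ with $n\perp\bfB$. By duality, $|n|\le\Gamma|v|$. The linearized flow equation gives $c'\bfB+n'=n\cdot\nb\bfB$. Taking the inner product with $\bfB$ and using $(n\cdot\bfB)'=0$, we get $|c'|\lesssim|n|$. Hence $|D\phi_\sigma|\lesssim1+|\sigma|$.

Given $x,y\in\bbR^3$ and $\sigma_0\in\bbR$, put $\gamma(r)=x+r(y-x)$. Choose $\sigma(r)$ with $\sigma(0)=\sigma_0$ so that the curve $r\mapsto\phi_{\sigma(r)}(\gamma(r))$ is orthogonal to $\bfB$. This is an ODE for $\sigma(r)$ whose right side grows at most linearly, so it is solvable on $[0,1]$. The curve has speed at most $\Gamma|x-y|$, and therefore
\begin{equation}\label{eq:parallel}
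|\phi_{\sigma(r)}(\gamma(r))-\phi_{\sigma_0}(x)|\le\Gamma|x-y|\qquad(0\le r\le1).
\end{equation}

\pfstep{(iii) Lipschitz first integrals}
Let $k\in\bbZ^3$ be orthogonal to $\mathbf m$. We claim that $k\cdot(\phi_\sigma(x)-x)$ is bounded. Suppose not, and let $d$ be the diameter of a period cube. After exchanging the endpoints and changing the sign of $k$ if necessary, we find $x$ and $\sigma_0>0$ with
\[
k\cdot(\phi_{\sigma_0}(x)-x)>(\Gamma+1)|k|d+1.
\]
For $y$ in a period cube containing $x$, \eqref{eq:parallel} gives $k\cdot(\phi_{\sigma(r)}(\gamma(r))-\gamma(r))>1$ for all $r$. So $\sigma(r)$ never vanishes, and $0<\sigma(1)\le C$ with $C$ independent of $y$.

By periodicity, every orbit thus increases $k\cdot x$ by $1$ within time $C$. Iterating, $k\cdot(\phi_\sigma(y)-y)\ge\sigma/C-C'$ for all $y$ and all $\sigma\ge0$. But the flow preserves volume, so the average of the left side over $\bbT^3$ is $\sigma\,k\cdot\mathbf m=0$. This proves the claim.

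Consequently $F_k(x)=\sup_\sigma k\cdot\phi_\sigma(x)$ is finite. It is constant on field lines, it is Lipschitz by \eqref{eq:parallel}, and $F_k-k\cdot x$ is periodic.

\pfstep{(iv) a closed field line with trivial linearized return map}
Since $\mathbf m$ is rational, there are independent $k,k'\in\bbZ^3$ orthogonal to it. The Lipschitz map $F=(F_k,F_{k'}):\bbT^3\to\bbT^2$ satisfies
\[
\int_{\bbT^3}\nb F_k\times\nb F_{k'}=(2\pi)^3\,k\times k'\ne0.
\]
So $J=|\nb F_k\times\nb F_{k'}|$ is positive on a set of positive measure. The coarea formula \cite[3.2.11]{Fed} states that $\int_EJ=\int_{\bbT^2}\mathcal H^1(E\cap F^{-1}(c))\,\ud c$ for measurable $E$. It shows that almost every fiber has finite length, and then that almost every point of $\{J>0\}$ lies in such a fiber. A field line contained in a set of finite length is closed. Hence the periodic points have positive measure.

The minimal period is lower semicontinuous on the set of periodic points. By Lusin's theorem, it is continuous on some compact subset $E$ of positive measure. Let $x_0$ be a density point of $E$, and let $\Pi$ be the first return map of its orbit on a small transversal disc. Points of $E$ near $x_0$ project along the flow to fixed points of $\Pi$. The fixed points therefore have density one at $x_0$, and so $D\Pi(x_0)=I$.

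\pfstep{(v) the perturbation}
Take a flow box at $x_0$ with coordinates $(\sigma,y_1,y_2)$, in which $\bfB=\rd_\sigma$ and which meets the closed orbit only in $\{y=0\}$. Let
\[
\beta=\curl\big(\tfrac12\chi(\sigma)\zeta(y)y_2^2\,\nb\sigma\big),
\]
where $\chi\ge0$ is a nonzero bump function and $\zeta$ is a cutoff equal to $1$ near $0$. Near the orbit, $\beta=\chi y_2\,\nb y_2\times\nb\sigma$, and $\nb y_2\times\nb\sigma$ is a nonvanishing multiple of $\rd_{y_1}$. So $\bfB+\delta\beta$ has the same mean and the same closed orbit. Its linearized return map is $\left(\begin{smallmatrix}1&c\delta\\0&1\end{smallmatrix}\right)$ with $c\ne0$. The powers of this matrix are unbounded, so $\Gamma_0(\bfB+\delta\beta)=\infty$ for every $\delta\ne0$.
\end{proof}

\section{Wave packets along field lines}\label{sec:wkb}

In this section $\alpha\le\frac12$. We put $\eta_*=\eta$ if $\alpha=\frac12$, and $\eta_*=0$ otherwise. Fix a smooth datum and an integer $m>s$.

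\subsection{Construction of the wave packets}
We use the following standard fact. Let $\Phi$ be smooth and real, let $a\in C_c^\infty$, and let $q$ be continuous with polynomial growth. Then, with $D=-i\nb$,
\begin{equation}\label{eq:multiplier}
\nrm{q(D/\lambda)(e^{i\lambda\Phi}a)-q(\nb\Phi)e^{i\lambda\Phi}a}\to0\qquad(\lambda\to\infty),
\end{equation}
uniformly over compact families of $(\Phi,a)$. For polynomials $q$ this is the Leibniz rule, and the general case follows by approximation.

\begin{proposition}\label{prop:wkb}
Let $\bfB_0(x)\ne0$, let $\xi\perp\bfB_0(x)$ be a unit vector, and let $\sigma_0\ne0$. Put $G=|\xi(\sigma_0)|$. There is $\tau_0>0$ such that, for every $\epsilon>0$, there are perturbations $b_\lambda$ on $[0,T]$, $T=\tau_0/\lambda$, with the following properties. They are supported in a fixed compact set, $\nrm{\nb^jb_\lambda}_{L^\infty}\lesssim_j\lambda^j$, and as $\lambda\to\infty$,
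\begin{gather}
\limsup\lambda^{-s}\nrm{b_\lambda(0)}_{H^s}\le2^s,\qquad\liminf\nrm{P_{>G\lambda/2}\,b_\lambda(T)}\ge\tfrac13e^{-\eta_*|\sigma_0|},\label{eq:wkb-size}\\
\limsup\int_0^T\nrm{\calL b_\lambda}+\nrm{\bfB_a\cdot\nb b_\lambda}\,\ud t\le\epsilon.\label{eq:wkb-error}
\end{gather}
\end{proposition}

\begin{proof}
\textit{(i) the phase.} Let $\Sigma$ be a small disc through $x$ orthogonal to $\bfB_0(x)$, and let $I$ be an open interval containing $0$ and $\sigma_0$. The map $(\sigma,y)\mapsto\phi_\sigma(y)$ immerses $I\times\Sigma$ in $M$. We work on this tube with the induced Euclidean structure. At each time our amplitudes will have supports of small diameter, on which the immersion is injective.

The function $\Phi_0(\sigma,y)=\xi\cdot(y-x)$ satisfies $\bfB_0\cdot\nb\Phi_0=0$, and $\nb\Phi_0=\xi(\sigma)$ on the central line. Consider the problem
\[
(\bfB_0\cdot\nb\Phi)|\nb\Phi|=p,\qquad\Phi|_{\sigma=0}=\Phi_0.
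\]
For $p=0$ it is solved by $\Phi_0$, and the characteristics are the field lines. By the method of characteristics, for small $p$ it has a solution on a slightly smaller tube, and this solution tends to $\Phi_0$ in $C^\infty$ as $p\to0$. We take $p\ne0$ and write
\[
\Xi=\nb\Phi,\qquad v=|\Xi|\bfB_0+(\bfB_0\cdot\Xi)\,\Xi/|\Xi|,\qquad\vartheta=\operatorname{sgn}\sigma_0.
\]
When $p=0$, the integral curve of $\vartheta v$ from $x$ is $\phi_{\sigma(\tau)}(x)$, where $\sigma'=\vartheta|\xi(\sigma)|$. Define $\tau_0$ by $\sigma(\tau_0)=\sigma_0$. Then $\int_0^{\tau_0}|\xi(\sigma(\tau))|\,\ud\tau=|\sigma_0|$.

\pfstep{(ii) the amplitude}
The Hermitian matrix $\mathsf C=i\Xi\times$ has an orthonormal eigenbasis $e,\bar e,\Xi/|\Xi|$, with eigenvalues $\vartheta|\Xi|,-\vartheta|\Xi|,0$. We choose $e$ smoothly on the tube. With $\tau=\lambda t$ and $S=\Phi-\vartheta p\tau$, set
\[
\tilde b=\lambda^{-1}\curl\big(e^{i\lambda S}(A_0+\lambda^{-1}A_1)\big)=e^{i\lambda S}\big(a_0+\lambda^{-1}a_1+\lambda^{-2}\curl A_1\big).
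\]
Here $A_0=\vartheta|\Xi|^{-1}\mathfrak a\,e$ for a scalar function $\mathfrak a(\tau,\cdot)$, so that $a_0=\mathfrak a\,e$ and $a_1=\mathsf CA_1+\curl A_0$.

Expand $\bfB_a$ in $t=\tau/\lambda$, and use \eqref{eq:multiplier} for the dissipation. Uniformly for $\tau\le\tau_0$, we obtain in $L^2$
\[
\calL\tilde b=e^{i\lambda S}\big(\lambda^2\mathsf Ma_0+\lambda(\mathsf Ma_1+\mathcal Ta_0)\big)+o(\lambda),\qquad\mathsf M=i\big((\bfB_0\cdot\Xi)\mathsf C-\vartheta p\big),
\]
where
\[
\mathcal Ta=\rd_\tau a+\bfB_0\cdot\nb(\mathsf Ca)+i(\bfB_0\cdot\Xi)\curl a+(\text{a smooth matrix})\,a.
\]
The equation for $\Phi$ gives $\mathsf Me=0$ and $\mathsf M\bar e=-2i\vartheta p\,\bar e$. In particular $\mathsf Ma_0=0$. We make the three components of $r=\mathsf Ma_1+\mathcal Ta_0$ vanish as follows.
\begin{itemize}
\item The $\Xi$-component vanishes automatically. Indeed, the nondissipative part of $\calL\tilde b$ is divergence-free, so its leading coefficient is orthogonal to $\Xi$. The dissipation contributes $\eta_*|\Xi|a_0$, which is also orthogonal to $\Xi$.
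\item The $e$-component does not involve $a_1$. Since $\bar e\cdot(i\zeta\times e)=\vartheta\,\zeta\cdot\Xi/|\Xi|$ for all $\zeta$, it equals $\rd_\tau\mathfrak a+\vartheta v\cdot\nb\mathfrak a+c\,\mathfrak a$ for a smooth function $c$. We solve this transport equation, with $\mathfrak a(0)$ supported near $x$ and $\nrm{\mathfrak a(0)}=1$.
\item Since $p\ne0$, the $\bar e$-component is removed by taking $A_1$ to be a suitable multiple of $\bar e$. It is supported in $\supp\mathfrak a$.
\end{itemize}
Thus $\nrm{\calL\tilde b}=o(\lambda)$. We set $b_\lambda=\Re\tilde b$.

\pfstep{(iii) the estimates}
Integration by parts gives
\[
\Re\brk{\calL\tilde b,\tilde b}=\tfrac12\tfrac{\ud}{\ud t}\nrm{\tilde b}^2+\eta\nrm{(-\Delta)^{\alpha/2}\tilde b}^2+O(\nrm{\tilde b}^2).
\]
Integrating in time and letting $\lambda\to\infty$, we find $\frac{\ud}{\ud\tau}\nrm{\mathfrak a}^2=-2\eta_*\int|\Xi||\mathfrak a|^2$.

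Take $|p|$ and $\supp\mathfrak a(0)$ small. Then on $\supp\mathfrak a(\tau)$ the function $|\Xi|$ is uniformly as close as we wish to $|\xi(\sigma(\tau))|$. Hence $\nrm{\mathfrak a(\tau)}\le1$ and $\nrm{\mathfrak a(\tau_0)}\ge\frac12e^{-\eta_*|\sigma_0|}$. Moreover, $|\Xi|\le2$ on $\supp\mathfrak a(0)$ and $|\Xi|\ge\frac34G$ on $\supp\mathfrak a(\tau_0)$. By nonstationary phase, $\nrm{b_\lambda(T)}^2\to\frac12\nrm{\mathfrak a(\tau_0)}^2$. Now \eqref{eq:wkb-size} follows from \eqref{eq:multiplier}.

Finally, $|\bfB_0\cdot\Xi|=|p|/|\Xi|$. So the left side of \eqref{eq:wkb-error} is at most $C|p|$, with $C$ independent of $p$. It remains to take $|p|\le\epsilon/C$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} for $s>1$, and of Theorem~\ref{thm:critical}}
Fix $N$ and $\delta>0$, and let $\kappa=\eta_*/s$. Consider smooth data with
\begin{equation}\label{eq:enough}
\Gamma_\kappa(\bfB_0)^s>6^{s+1}(N+1)/\delta.
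\end{equation}
Such data are dense. This follows from Proposition~\ref{prop:dense} in the setting of Theorem~\ref{thm:main}, and from Lemma~\ref{lem:zero} in that of Theorem~\ref{thm:critical}. It therefore suffices to find, for each of them, a perturbation that satisfies \eqref{eq:criterion} and $\nrm{b(0)}_{H^s}\le\delta$.

Choose $x,\xi$ and $\sigma_0\ne0$ so that $G^se^{-\eta_*|\sigma_0|}$ exceeds the right side of \eqref{eq:enough}. Apply Proposition~\ref{prop:wkb} with $C_a\epsilon=\frac1{12}e^{-\eta_*|\sigma_0|}$, and put
\[
b=\varepsilon b_\lambda,\qquad\varepsilon=\delta(3\lambda)^{-s},\qquad R=G\lambda/2.
\]
For large $\lambda$ we have $\nrm{b(0)}_{H^s}\le\delta$ and $T\le1/N$. Since $s>1$, we have $\varepsilon\lambda\to0$. Therefore
\[
\int_0^T\nrm{\nb b}_{W^{1,\infty}}\,\ud t\lesssim\varepsilon\lambda=o(1),\qquad\int_0^T\nrm{Q(b)}+\nrm{b\cdot\nb b}\,\ud t\lesssim\varepsilon^2\lambda=o(\varepsilon).
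\]
Also $T^{m+1}+\int_0^T\nrm b\,\ud t=o(\varepsilon)$. It follows that $\calE(b)\le(\frac1{12}e^{-\eta_*|\sigma_0|}+o(1))\varepsilon$. By the choice of $G$,
\[
(N+1)R^{-s}=\frac{6^s(N+1)}{\delta G^s}\,\varepsilon<\tfrac16e^{-\eta_*|\sigma_0|}\varepsilon.
\]
Since $\frac1{12}+\frac16<\frac13$, \eqref{eq:wkb-size} gives \eqref{eq:criterion} for large $\lambda$. \qed

\section{A resonant cascade}\label{sec:cascade}

\subsection{Construction of the cascade}

\begin{proposition}\label{prop:cascade}
Let $0<s<\frac32$, $G>1$ and $\epsilon>0$. There are $T_*,V>0$ and a smooth, real, compactly supported, divergence-free field $W$ on $[0,T_*]\times\bbR^3$ such that
\begin{gather*}
\nrm{W(0)}_{\dot H^s}\le2G^sV,\qquad\nrm{P_{>G^2}W(T_*)}\ge V,\\
e^{C_0\int_0^{T_*}\nrm{\nb^2W}_{L^\infty}\ud t}\int_0^{T_*}\nrm{\rd_tW+Q(W)}\,\ud t\le\epsilon V.
\end{gather*}
\end{proposition}

\begin{proof}
We choose four parameters in this order: the length $n$ of the chain, a small tilt $\beta$, the strength $K$ of a uniform field, and a cutoff radius $L$. Implicit constants may depend on $G$ and $s$.

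\pfstep{(i) a chain of triads}
Let $\omega(k)=k_3|k|$, and identify $\bbR^2$ with $\mathbb C$. Choose points $k_0^\flat,\dots,k_n^\flat\in\bbR^2$, with $k_j^\flat$ within $n^{-3}$ of $G^{4(1+i)j/n}$, whose real coordinates are algebraically independent over $\bbQ$. Put
\[
k_j=(k_j^\flat,\beta d_j),\quad q_j=k_{j+1}-k_j,\quad r_j=|k_j|,\quad\rho_j=|q_j|,\quad S=\{\pm k_j,\pm q_j\}.
\]
For large $n$ and $\beta=0$, we have $r_j\simeq1$ and $\rho_j\simeq r_{j+1}-r_j\simeq n^{-1}$. Moreover, the angle between $k_j$ and $q_j$ is close to $\pi/4$. These properties persist for small $\beta$.

We determine $d_j$ by $d_0=1$ and
\begin{equation}\label{eq:resonance}
d_{j+1}(r_{j+1}-\rho_j)=d_j(r_j-\rho_j).
\end{equation}
For $\beta=0$ this is a recursion, and the $d_j$ are positive and strictly decreasing. The implicit function theorem extends the solution to small $\beta$. For $\beta\ne0$, \eqref{eq:resonance} says exactly that $\omega(k_{j+1})=\omega(k_j)+\omega(q_j)$.

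For $k,k'\in S$ with $k'\ne\pm k$, set $\Omega^\pm=\omega(k)+\omega(k')\mp\omega(k+k')$. We claim that, for small $\beta\ne0$, we have $k+k'\ne0$ and
\begin{equation}\label{eq:nonres}
\Omega^-\ne0,\qquad\Omega^+=0\iff k+k'\in S.
\end{equation}
Regard $k+k'$ as a nonzero integer combination of the $k_j$. Inspection shows that there are only two possibilities. Either $\{k,k',-k-k'\}=\pm\{k_j,q_j,-k_{j+1}\}$ for some $j$, or the combination is not proportional to any element of $S$. In the first case, $\Omega^+=0$ and $\Omega^-=2\omega(k+k')\ne0$.

In the second case, write $k=(k^\flat,\beta d)$ and $k'=(k'^\flat,\beta d')$. Then
\begin{equation}\label{eq:limit}
\lim_{\beta\to0}\beta^{-1}\Omega^\pm=d|k^\flat|+d'|k'^\flat|\mp(d+d')|k^\flat+k'^\flat|,
\end{equation}
where $d,d'$ are now evaluated at $\beta=0$. Let $\mathbb F$ be the field generated over $\bbQ$ by the coordinates of the $k_j^\flat$ and the lengths $|l^\flat|$, $l\in S$. By \eqref{eq:resonance}, $d,d'\in\mathbb F$.

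The squared length of a nonzero integer combination of the $k_j^\flat$ is an irreducible polynomial in the coordinates. Nonproportional combinations give nonproportional polynomials. By unique factorization, the product of $|k^\flat+k'^\flat|^2$ with any collection of the $|l^\flat|^2$ is not the square of a rational function. The description of square roots in a multiquadratic extension then gives $|k^\flat+k'^\flat|\notin\mathbb F$. So \eqref{eq:limit} could vanish only if $d'=-d\ne0$ and $|k^\flat|=|k'^\flat|$. The last equality contradicts algebraic independence, and \eqref{eq:nonres} follows.

\pfstep{(ii) the resonant system}
For $k\ne0$, let $h_k\in\mathbb C^3$ be a unit vector with $ik\times h_k=|k|h_k$ and $h_{-k}=\bar h_k$. Put $\gamma_j=\bar h_{k_{j+1}}\cdot(h_{k_j}\times h_{q_j})$. For horizontal $k$, we may take $h_k=(e_3-ie_3\times k/|k|)/\sqrt2$. Hence, at $\beta=0$, $|\gamma_j|$ is $2^{-3/2}$ times the sum of the sines of the angles of the triangle with sides $k_j,q_j,k_{j+1}$. So $|\gamma_j|\simeq1$ for small $\beta$. We choose the phases of the $h_{q_j}$ so that $\gamma_j<0$.

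For a field $Ke_3+w$, the equation $\rd_t\bfB+Q(\bfB)=0$ becomes
\begin{equation}\label{eq:guide}
\rd_tw+K\rd_3\curl w+Q(w)=0.
\end{equation}
Consider
\[
w_0=\sum_{k\in S}z_k(t)\,h_k\,e^{i(k\cdot x-K\omega(k)t)},
\]
with real amplitudes $z_{\pm k_j}=z_j$ and $z_{\pm q_j}=y_j$. Summing over unordered pairs, we have
\[
Q(w_0)=\sum_{\{k,k'\}}(|k|-|k'|)\,z_kz_{k'}\,\curl\big(h_k\times h_{k'}\,e^{i(k+k')\cdot x}\big)\,e^{-iK(\omega(k)+\omega(k'))t}.
\]
Pairs with $k'=\pm k$ do not contribute. We split each remaining term along $h_{k+k'}$ and $\bar h_{k+k'}$, and call a component \emph{resonant} if the corresponding $\Omega^+$ or $\Omega^-$ vanishes. By \eqref{eq:nonres}, the resonant components cancel $(\rd_t+K\rd_3\curl)w_0$ exactly when
\begin{equation}\label{eq:ode}
z_j'=A_{j-1}y_{j-1}z_{j-1}-A_j^*y_jz_{j+1},\qquad y_j'=(A_j^*-A_j)z_jz_{j+1}.
\end{equation}
Here $y_{-1}=y_n=0$, and
\[
A_j=|\gamma_j|r_{j+1}(r_j-\rho_j)\simeq1,\qquad A_j^*=|\gamma_j|r_j(r_{j+1}-\rho_j)\simeq1,
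\]
so that $A_j^*-A_j=|\gamma_j|\rho_j(r_{j+1}-r_j)\simeq n^{-2}$. The system conserves $\sum z_j^2+\sum y_j^2$, so its solutions are global.

\pfstep{(iii) transport along the chain}
Define $\varpi_0=1$ and $\varpi_{j+1}/\varpi_j=(A_j^*/A_j)^{1/2}$, so that $\varpi_j=1+O(n^{-1})$. In the variables $Z_j=\varpi_jz_j$ and $c_j=(A_jA_j^*)^{1/2}y_j$, system \eqref{eq:ode} becomes
\[
Z_j'=c_{j-1}Z_{j-1}-c_jZ_{j+1},\qquad c_j'=\mu_jZ_jZ_{j+1},
\]
with constants $\mu_j\simeq n^{-2}$. It conserves $\sum_jZ_j^2$ and each of the Manley--Rowe quantities $c_j^2-\mu_j\sum_{i>j}Z_i^2$.

Fix a real $F\in C_c^\infty(0,\frac14)$ with $\nrm F=1$, and set
\[
c_*=n^{(s-1)/2},\qquad T_*=\frac n{4c_*},\qquad\tilde Z_j(t)=n^{-1/2}F\Big(\frac{j-2c_*t}n\Big).
\]
Take the initial data $Z(0)=\tilde Z(0)$ and $c_j(0)=c_*$ for $0\le j<n$. The conservation laws give $|c_j^2-c_*^2|\lesssim n^{-2}$. Since $c_*\gg n^{-1}$, it follows that $|c_j-c_*|\lesssim n^{-2}c_*^{-1}$ for all time.

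On $[0,T_*]$, the sequence $\tilde Z$ vanishes near the ends of the chain. By Taylor's formula, it solves $\tilde Z_j'=c_*(\tilde Z_{j-1}-\tilde Z_{j+1})$ up to an error $O(c_*n^{-3})$ in $\ell^2$. The matrix of the equation for $Z$ is antisymmetric, so
\[
\nrm{Z(T_*)-\tilde Z(T_*)}_{\ell^2}\lesssim T_*\big(c_*n^{-3}+n^{-2}c_*^{-1}\big)\lesssim n^{-2}+n^{-s}.
\]
For large $n$, we have $r_j\le G$ on the support of $\tilde Z(0)$ and $r_j>G^2$ on the support of $\tilde Z(T_*)$. Furthermore, $\sum_j\rho_j^{2s}y_j(0)^2\lesssim n^{1-2s}c_*^2=n^{-s}$. Since $s>0$, we may fix $n$, and then $\beta$, so that
\begin{equation}\label{eq:transfer}
\sum_{k\in S}|k|^{2s}z_k(0)^2<3G^{2s},\qquad\sum_{k\in S,\ |k|>G^2}z_k(T_*)^2>\tfrac32.
\end{equation}

\pfstep{(iv) removal of the nonresonant terms}
Each nonresonant component of $Q(w_0)$ has an associated number $\Omega=\Omega^\pm\ne0$. Let $w_1$ be the sum of these components, each divided by $iK\Omega$. Then $w=w_0+w_1$ is a real divergence-free trigonometric sum in $x$, with finitely many fixed nonzero wave vectors. Uniformly on $[0,T_*]$, the coefficients of $w_0$ are bounded independently of $K$, those of $w_1$ are $O(K^{-1})$, and $w$ solves \eqref{eq:guide} up to an error $O(K^{-1})$ in $L^\infty$. We can write $w=\curl\mathcal A$, where all spatial derivatives of $\mathcal A$ are bounded independently of $K\ge1$.

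\pfstep{(v) localization}
Let $\chi_L$ equal $1$ on $\{|x|\le L\}$ and $0$ on $\{|x|\ge L+1\}$, with derivatives bounded uniformly in $L$. Let $\mathbf G\in C_c^\infty(\bbR^3)$ be divergence-free and equal to $e_3$ on $\{|x|\le2\}$. Set
\[
W=K\,\mathbf G(x/L)+\curl(\chi_L\mathcal A),\qquad V=|\{|x|\le L\}|^{1/2}.
\]
For $L\ge K$, the norm $\nrm{\nb^2W}_{L^\infty}$ is bounded independently of $K$ and $L$. The residual $\rd_tW+Q(W)$ is $O(K^{-1})$ on $\{|x|\le L\}$. It is $O_K(1)$ on the shell $\{L\le|x|\le L+1\}$, whose volume is $O(L^2)$. Elsewhere it is $O(K^2L^{-2})$, on a set of volume $O(L^3)$. The last inequality of the proposition follows by taking first $K$ and then $L$ large.

As $L\to\infty$, we have $\nrm{K\mathbf G(\cdot/L)}_{\dot H^s}=O(KL^{-s}V)=o(V)$. We also have $\nrm{\chi_L}/V\to1$ and $\nrm{\nb\chi_L}_{H^2}=o(V)$. Thus the Fourier transform of $V^{-1}\chi_Le^{ik\cdot x}$ concentrates at $k$, and different wave vectors become orthogonal. The first two inequalities now follow from \eqref{eq:transfer}, again for large $K$ and then large $L$.
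\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} for $s<\frac32$ and $\alpha\le1$}
Fix $N$, $\delta>0$ and any smooth datum, and take $m=0$. Choose $G>1$ with $\delta G^s>6(N+1)$. Let $W$ be given by Proposition~\ref{prop:cascade} with $\epsilon=1/(4C_a)$. For small $\ell>0$, define in a coordinate ball of $M$
\[
b(t,x)=a\,W\Big(\frac{at}{\ell^2},\frac x\ell\Big),\qquad a=\frac{\delta\,\ell^{s-3/2}}{3G^sV},\qquad T=\frac{\ell^2T_*}a,\qquad R=\frac{G^2}\ell.
\]
Put $\varepsilon=a\ell^{3/2}V=\delta\ell^s/(3G^s)$. As $\ell\to0$, we have $a\to\infty$ and $T=o(\varepsilon)$. The rescaled Fourier sums in the periodic directions converge to the corresponding integrals. Hence, for small $\ell$,
\[
\nrm{b(0)}_{H^s}\le\delta,\qquad\nrm{P_{>R}b(T)}\ge(1-o(1))\varepsilon.
\]

We now estimate $\calE(b)$. The terms $(\calL-\rd_t)b$, $\bfB_a\cdot\nb b$ and $b$ are $O(\ell^{-2}\varepsilon)$ in $L^2$, so their time integrals are $O(\varepsilon/a)$. The time integral of $\nrm{b\cdot\nb b}$ is $O(\ell\varepsilon)$, and that of $\nrm{\nb b}_{L^\infty}$ is $O(\ell)$. Finally,
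\[
\int_0^T\nrm{\nb^2b}_{L^\infty}\,\ud t=\int_0^{T_*}\nrm{\nb^2W}_{L^\infty}\,\ud t,\qquad
\int_0^T\nrm{\rd_tb+Q(b)}\,\ud t=\frac\varepsilon V\int_0^{T_*}\nrm{\rd_tW+Q(W)}\,\ud t.
\]
Therefore $\calE(b)\le(\frac14+o(1))\varepsilon$. Since $(N+1)R^{-s}<\varepsilon/2$, condition \eqref{eq:criterion} holds for small $\ell$. Together with Section~\ref{sec:wkb}, this completes the proof of Theorem~\ref{thm:main}. \qed

\section{Proof of nonexistence for smooth data}\label{sec:smooth}

We now prove Theorem~\ref{thm:smooth}, so $\eta=0$ and $\barB=0$.

\pfstep{(i) choice of the background}
A field with compact support in $\Omega$ vanishes on some ball in $\Omega$. Adding a small compactly supported curl there, we see that it suffices to consider smooth data with
\[
\bfB_0=\delta x_2e_1\quad\text{on a ball }D\subset\Omega
\]
for some $\delta>0$. Here we have placed the origin at the center of $D$. Fix $N$ and an integer $k\ge0$. We construct perturbations $b$ such that $b(0)$ is supported in $D$ and $\nrm{b(0)}_{H^k}\to0$, and such that \eqref{eq:stability} is incompatible with a bound by $N$ in either $H^{5/2}$ or $W^{2,\infty}$.

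For a large parameter $\lambda$, set
\[
m=3k+8,\qquad\varepsilon=\lambda^{-(m-1)},\qquad\mu=(\log\lambda)^2,\qquad\Lambda(t)=\lambda^2e^{\delta\lambda t},
\]
and define $T$ by $\varepsilon\Lambda(T)^{5/2}=\lambda^{1/2}$. Then $T\simeq\lambda^{-1}\log\lambda$. Moreover, $T^m(\mu\Lambda(T))^2\to0$ and $T^{m+1}=o(\varepsilon)$.

\pfstep{(ii) Lagrangian coordinates}
Let $X_t$ be the volume-preserving flow of $\bfV_a$, and write $X_t^*F=(DX_t)^{-1}F\circ X_t$. For $t\le1$, the map $X_t^*$ and its inverse are uniformly bounded on $L^2$, $H^{5/2}$ and $W^{2,\infty}$. For divergence-free $F$,
\[
\rd_t(X_t^*F)=X_t^*\big(\rd_tF-\curl(\bfV_a\times F)\big),\qquad X_t^*\curl F=\curl(\mathsf g\,X_t^*F),
\]
where $\mathsf g=DX_t^\top DX_t=I+O(t)$ in every $C^j$ norm. The induction equation for $\bfB_a$ holds up to $O(t^m)$, so the first identity gives
\begin{equation}\label{eq:frozen}
X_t^*\bfB_a=\delta x_2e_1+O(t^m)\quad\text{on }D
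\end{equation}
in every $C^j$ norm. The term $\curl((\curl b)\times\bfB_a)$ is a Lie bracket, and Lie brackets commute with $X_t^*$. Hence, if $\tilde b=X_t^*b$ is supported in $D$,
\begin{equation}\label{eq:lagrangian}
X_t^*\calL b=\rd_t\tilde b+\delta\,\mathcal M(\mathsf g\tilde b)+O(t^m\nrm{\tilde b}_{H^2})\quad\text{in }L^2,
\end{equation}
where $\mathcal MF=x_2\rd_1\curl F-(\curl F)_2\,e_1$.

\pfstep{(iii) the wave packet}
Fix nonzero real functions $f_0\in C_c^\infty(1,2)$ and $\zeta(x_1,x_3)\in C_c^\infty$, the latter with small support near $0$. Put
\[
Y=\Lambda x_2,\quad E=e^{i\lambda x_1}\zeta,\quad\Theta(Y)=\mu^{-3}e^{i\mu Y}f_0(Y),\quad\Psi=\Theta'',\quad\Upsilon=\Psi'-\frac\Psi{2Y},
\]
and define
\[
\tilde b=\curl\big(\Lambda^{-1/2}\Psi E\,e_3+\lambda^{-1}\Lambda^{1/2}\Upsilon E\,e_2\big),\qquad\tilde b^0=\Lambda^{1/2}E\,(\Psi',0,i\Upsilon).
\]
Write $F=\calO(A)$ if $F$ is supported where $1\le Y\le2$ and $(x_1,x_3)\in\supp\zeta$, and
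\[
|\rd_1^i\rd_2^j\rd_3^lF|\lesssim_{i,j,l}A\,\Lambda^{1/2}\lambda^{i+l}(\mu\Lambda)^j\qquad\text{for all }i,j,l.
\]
This implies $\nrm F\lesssim A$. Since $x_2\simeq\Lambda^{-1}$ on the support, $\mathcal M$ maps $\calO(A)$ to $\calO(\lambda\mu A)$. Using $\Lambda\ge\lambda^2$, we have for $t\le T$
\[
\tilde b=\calO(1),\qquad\tilde b-\tilde b^0=\calO(\lambda^{-1}),\qquad\rd_t(\tilde b-\tilde b^0)=\calO(\mu),\qquad(\mathsf g-I)\tilde b=\calO(T).
\]

Next we compute the error of $\tilde b^0$. Terms in which a derivative falls on $\zeta$ are $\calO(\mu)$, and the second component of $\mathcal M\tilde b^0$ is $\calO(\lambda^2/\Lambda)$. Therefore
\[
\rd_t\tilde b^0+\delta\mathcal M\tilde b^0=\delta\lambda\Lambda^{1/2}E\,\Big(Y\Psi''+\tfrac12\Psi'-(Y\Upsilon)',\ 0,\ i\big(Y\Upsilon'+\tfrac12\Upsilon-Y\Psi''\big)\Big)+\calO(\mu).
\]
By the definition of $\Upsilon$, the first entry vanishes and the third equals $i\Psi/(4Y)$, which is of size $\mu^{-1}$.

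Let $b=\varepsilon\,(X_t^*)^{-1}\Re\tilde b$. Then $\nrm{b(0)}_{H^k}\lesssim\varepsilon(\mu\lambda^2)^k\to0$. From \eqref{eq:lagrangian} and the preceding bounds,
\[
\int_0^T\nrm{\calL b}\,\ud t\lesssim\varepsilon T\Big(\frac\lambda\mu+\lambda\mu T+\mu+T^m(\mu\Lambda(T))^2\Big)=o(\varepsilon).
\]
By \eqref{eq:frozen}, $\nrm{\bfB_a\cdot\nb b}+\nrm b\lesssim\varepsilon$. Since $\Lambda$ grows exponentially at rate $\delta\lambda$,
\[
\int_0^T\nrm b_{W^{2,\infty}}\,\ud t\lesssim\frac{\varepsilon\mu^2\Lambda(T)^{5/2}}\lambda=\mu^2\lambda^{-1/2}\to0.
\]
The pointwise bounds give $\nrm{Q(b)}+\nrm{b\cdot\nb b}\lesssim\varepsilon^2\mu^2\Lambda^{5/2}$, whose time integral is likewise $o(\varepsilon)$. Hence $\calE(b)=o(\varepsilon)$.

\pfstep{(iv) growth of the norms}
Let $\bfB$ be the magnetic field of any admissible solution to which \eqref{eq:stability} applies. From now on, everything is evaluated at $t=T$. Let $F$ be the first component of $X_T^*(\bfB-\bfB_a)$, and let
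\[
\theta=\Re\tilde b^0_1=\rd_2^3\Re\big(\Lambda^{-5/2}\Theta E\big).
\]
We have $\nrm\theta\simeq1$ and, by \eqref{eq:stability}, $\nrm{F-\varepsilon\theta}=o(\varepsilon)$. Thus $\brk{F,\theta}\gtrsim\varepsilon$.

On the other hand, $\nrm\theta_{H^{-3}}\lesssim\Lambda^{-3}$, so interpolation gives $\nrm\theta_{H^{-5/2}}\lesssim\Lambda^{-5/2}$. Two integrations by parts also give
\[
|\brk{F,\theta}|\le\nrm{\rd_2^2F}_{L^\infty}\nrm{\Lambda^{-3/2}\Theta'E}_{L^1}\lesssim\Lambda^{-5/2}\nrm F_{W^{2,\infty}}.
\]
Consequently,
\[
\min\big\{\nrm F_{H^{5/2}},\ \nrm F_{W^{2,\infty}}\big\}\gtrsim\varepsilon\Lambda^{5/2}=\lambda^{1/2}.
\]
The field $\bfB_a$ is bounded in both norms independently of $\lambda$. So, for large $\lambda$, an $L^2$-neighborhood of $(\bfu_0,\bfB_0+b(0))$ is disjoint from $\calS_N(H^{5/2})\cup\calS_N(W^{2,\infty})$. Since $k$ was arbitrary, both sets are nowhere dense in $\calU\times\calB^\infty(\Omega)$. \qed

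\end{document}
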